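\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\EQ}{\mathbb E^{\mathbb Q}}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\boldsymbol 1}
\def\P{{\mathbb P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[Branching with selection and optimal stopping]{The selection problem for branching particle systems and optimal stopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a branching random walk or a branching L\'evy process in which only the $N$ rightmost particles are kept, the selection problem is to show that a large population takes the shape of the slowest travelling wave. We solve this problem for non-lattice displacements whenever the infimum that defines the minimal speed is finite and attained. We also determine how long selection takes from the worst initial configuration, and we show that every faster wave can be observed before that time. The proofs rest on a description of the infinite population as the value of an optimal stopping problem.
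\end{abstract}

\maketitle

\section{Introduction}

In a Brunet--Derrida system \cite{BD,BDMM}, particles on the line move and reproduce independently, and only the $N$ rightmost ones survive. As $N\to\infty$, their distribution follows a deterministic equation with a continuum of travelling waves. The selection problem is to prove that the finite population nevertheless settles on the slowest wave. The question goes back to Fisher \cite{Fi}, who expected any higher speed to be temporary because there are so few individuals at the tip of the front.

Convergence of the \emph{speed} was proved by B\'erard and Gou\'er\'e \cite{BG} in discrete time, and by Durrett and Remenik \cite{DR} for a model in continuous time. Groisman and Jonckheere \cite{GJ} conjectured that also the \emph{shape} of the population in equilibrium converges, both for the model of \cite{DR} and for branching Brownian motion, and they proposed the study of branching L\'evy processes from the same point of view; see also Maillard \cite{M}. In the Brownian case the limit equation is a free boundary problem \cite{DFPS,BBP}, and the conjecture was proved by Berestycki and Tough \cite{BT}. The long-time behaviour of this free boundary problem was then determined by Berestycki, Penington and Tough \cite{BPT}. The argument in \cite{BT} uses the stretching lemma for parabolic equations, which is not available for general jump distributions. Moreover, it is carried out in equilibrium, so it does not tell how long a faster wave can last.

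In the present article we prove that the slowest wave is selected for branching random walks in discrete and continuous time and for branching L\'evy processes. No density or symmetry is assumed, and one exponential moment of the right tail suffices. Our main result is that selection has taken place at time $t_N$, for all initial configurations, if and only if $\liminf t_N/\log N$ is at least an explicit constant, possibly infinite. At earlier times, a population founded by a single particle passes through all the faster waves, in order of decreasing speed. To our knowledge, these two statements are new also for Brownian motion.

Our starting point is the theorem of Ekstr\"om and Janson \cite{EJ} on the inverse first-passage problem. If a Brownian motion is killed at a boundary so that its survival function is $g$, then the distribution function of the surviving paths is the value of an optimal stopping problem with pay-off $g(t-\gamma)$. An infinite population that grows at rate $r$ and is kept at constant size corresponds to $g(t)=e^{-rt}$. The stopping problem makes sense for any process with stationary independent increments, and the unknown boundary does not appear in it. We may therefore compare the population at two different times by transferring a stopping rule from one horizon to the other. We do so by replacing a piece of the path, at a random time, with a longer or shorter piece. This changes the law of the path very little, and it follows that the population is close to a travelling wave. The device is a non-linear relative of the argument by which Kingman and Orey \cite{KO} proved ratio limit theorems for Markov chains. The additional difficulty here is that a stopping rule may not anticipate the replacement.

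We do not treat lattice displacements, or the degenerate case in which the slowest wave is a point mass.

\section{Assumptions and main results}

The set of times, denoted by $\T$, is either $\{0,1,2,\dots\}$ or $[0,\infty)$.

\begin{definition}
The {\em $N$-particle system} $X_1(t),\dots,X_N(t)$, its growth rate $r>0$ and the associated process $S$, with $S_0=0$, are given in one of the following ways.
\begin{itemize}
\item[(i)] {\em Discrete time.} Independently of the others, a particle at $x$ is replaced by children at $x+\xi_1,\dots,x+\xi_\nu$. Here $(\xi_1,\dots,\xi_\nu)$ has a fixed law, with $\nu\ge1$, $\E\nu>1$ and $\E\nu^2<\infty$. The $N$ rightmost children are kept. We put $r=\log\E\nu$, and $S$ is the random walk with $\E f(S_1)=e^{-r}\E\sum_i f(\xi_i)$.
\item[(ii)] {\em Continuous time.} The particles move as independent copies of a L\'evy process $L$. At rate $r$ each particle gives birth to a child, whose displacement from the parent has law $\rho$, and the leftmost of the $N+1$ particles is then removed. The process $S$ is the sum of $L$ and an independent compound Poisson process with L\'evy measure $r\rho$.
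\end{itemize}
The {\em free system} is the same branching process without removals.
\end{definition}

Case (i) contains the model of \cite{BDMM,BG}. Case (ii) gives the model of \cite{DR} when $L=0$, and the branching L\'evy process with selection of \cite{GJ} when $\rho=\delta_0$. Let
\[\psi(\lambda):=r+\log\E e^{\lambda S_1},\qquad \lambda\ge0.\]
We assume throughout that
\begin{itemize}
\item[(A1)] the law of $S_1$ is not concentrated on any set $a+b\mathbb Z$;
\item[(A2)] $v:=\inf_{\lambda>0}\psi(\lambda)/\lambda$ is finite and is attained at some $\theta\in(0,\infty)$.
\end{itemize}

\begin{remark}
Suppose that $\psi(\lambda)<\infty$ for some $\lambda>0$, and let $\bar s$ be the essential supremum of $S_1$. The function $\psi(\lambda)/\lambda$ is lower semi-continuous, with limits $\infty$ at $0$ and $\bar s$ at $\infty$. If $\bar s<\infty$, then $\psi(\lambda)-\lambda\bar s$ decreases to $\log(e^r\P(S_1=\bar s))$. Thus (A2) holds unless $e^r\P(S_1=\bar s)\ge1$, which is the degenerate case mentioned above. We do not require $\psi$ to be finite beyond $\theta$. Without an exponential moment no shape is selected; see the end of Section~\ref{S:time}.
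\end{remark}

The function $\psi$ is continuous and strictly convex on $[0,\theta]$. Define
\[c_\lambda:=\psi(\lambda)/\lambda,\qquad H(\lambda):=\psi(\lambda)-\lambda\psi'(\lambda),\qquad 0<\lambda\le\theta,\]
with the left derivative at $\theta$. Then $H$ decreases strictly and continuously from $H(0+)=r$ to $H(\theta)\ge0$, and $c_\lambda$ decreases strictly from $\infty$ to $v$. Set
\[K_*:=1/H(\theta)\in(1/r,\infty].\]

A {\em profile} is a non-increasing right-continuous function $U:\R\to[0,1]$. The profile of the $N$-particle system is
\[U^N_t(x):=N^{-1}\#\{i:X_i(t)>x\}.\]
For a profile $U$ and $t\in\T$, consider the optimal stopping problem
\begin{equation}\label{Phi}
\Phi_tU(x):=\inf_{\gamma}\E\left[e^{r\gamma}\one_{\{\gamma<t\}}+e^{rt}U(x-S_t)\one_{\{\gamma=t\}}\right],
\end{equation}
where $\gamma$ ranges over the stopping times of $S$ with values in $\T\cap[0,t]$.

\begin{remark}
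For Brownian motion and $U=\one_{(-\infty,0)}$, this is the problem of \cite{EJ} with $g(t)=e^{-rt}$, reflected in space and divided by $g(t)$. Proposition~\ref{hydro} below shows that $\Phi_t$ is the limit of the particle dynamics.
\end{remark}

\begin{definition}
A {\em travelling wave} with speed $c$ is a profile $W$ such that $W(-\infty)=1$, $W(\infty)=0$ and $\Phi_tW=W(\cdot-ct)$ for all $t\in\T$.
\end{definition}

\begin{theorem}\label{Twaves}
{\bf (The travelling waves.)}
There is no travelling wave with speed less than $v$. For each $\lambda\in(0,\theta]$ there is a travelling wave $W_\lambda$ with speed $c_\lambda$, and it is unique up to translation. It is continuous, and it is strictly decreasing on $\{W_\lambda<1\}$.
\end{theorem}

Existence and uniqueness of the waves were proved in \cite{DR} for the model considered there. In \cite{GJ} the waves are described as quasi-stationary distributions, and Proposition~\ref{qsd} shows that this description gives the same waves as ours.

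With $\|\cdot\|$ the supremum norm, define
\[d_\lambda(U):=\inf_{a\in\R}\|U(a+\cdot)-W_\lambda\|,\qquad \Delta_N(t):=\sup\E\, d_\theta(U^N_t),\]
where the supremum is over all initial configurations in $\R^N$. By Theorem~\ref{Twaves}, $d_\lambda(U_n)\to0$ means that $U_n\to W_\lambda$ uniformly when all profiles are centred at their medians. The following is our main result.

\begin{theorem}\label{Tmain}
{\bf (Selection of the slowest wave.)}
Let $t_N\in\T$. Then $\Delta_N(t_N)\to0$ as $N\to\infty$ if and only if
\[\liminf_{N\to\infty}\frac{t_N}{\log N}\ge K_*.\]
\end{theorem}

The necessity of the condition comes from the next theorem.

\begin{theorem}\label{Tfast}
{\bf (The faster waves.)}
Let $0<\lambda<\theta$ and $t_N/\log N\to1/H(\lambda)$. If the rightmost particle is initially at distance at least $\lambda^{-1}\log N$ from all the others, then $\E\,d_\lambda(U^N_{t_N})\to0$.
\end{theorem}

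\begin{remark}
An initial gap of size $(\log N)^2$ works for all $\lambda$, so one and the same system displays every wave. If $\psi$ is finite beyond $\theta$, then $H(\theta)=0$, and the condition in Theorem~\ref{Tmain} is $t_N/\log N\to\infty$. For instance, for branching Brownian motion with $r=1$, the wave seen at time $K\log N$, $K>1$, has $\lambda=\sqrt{2(1-1/K)}$. A finite $K_*$ can occur when $\theta$ is the endpoint of the domain of $\psi$.
\end{remark}

\begin{theorem}\label{Teq}
{\bf (Equilibrium.)}
The $N$-particle system seen from its leftmost particle has a unique invariant law, to which it converges in total variation. Under this law, $\E\,d_\theta(U^N)\to0$ as $N\to\infty$.
\end{theorem}

Sections~\ref{S:aux}--\ref{S:horizon} concern the problem \eqref{Phi} and lead to Theorem~\ref{Twaves}. The particle system is compared with \eqref{Phi} in Section~\ref{S:particles}. Theorems~\ref{Tmain} and~\ref{Tfast} are proved in Section~\ref{S:time}, and Theorem~\ref{Teq} in Section~\ref{S:eq}.

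\section{Auxiliary results}\label{S:aux}

Write $P_tf(x):=\E f(x-S_t)$ and $T_tU:=\min\{1,e^{rt}P_tU\}$. As in \cite{EJ}, we begin with a discrete problem. Given a partition $\pi=\{0=s_0<\dots<s_n=t\}\subseteq\T$, define
\begin{equation}\label{scheme}
V_n:=U,\qquad V_j:=T_{s_{j+1}-s_j}V_{j+1},\qquad \Phi^\pi_tU:=V_0.
\end{equation}

\begin{lemma}\label{Lscheme}
The infimum in \eqref{Phi} over stopping times with values in $\pi$ equals $\Phi_t^\pi U(x)$. It is attained by stopping at the first $s_j<t$ with $V_j(x-S_{s_j})=1$, and at $t$ if there is none. If $\pi$ has mesh $\delta$, then
\[e^{-r\delta}\Phi^\pi_tU\le\Phi_tU\le\Phi^\pi_tU.\]
In discrete time, $\Phi_t=T_1^t$.
\end{lemma}

\begin{proof}
The first two statements and the last one are backward induction, see \cite[Chapter I.1]{PS}. Rounding a stopping time up to the next point of $\pi$ multiplies the pay-off by at most $e^{r\delta}$, since $U\le1$.
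\end{proof}

\begin{lemma}\label{Lprop}
The maps $\Phi_t$ form a semigroup on the set of profiles. They preserve order, are concave and commute with translations. Moreover,
\begin{gather}
\Phi_tU-\Phi_tV\le e^{rt}P_t(U-V)^+,\label{lip}\\
P_t\min\{1,e^{rt}U\}\le\Phi_tU\le T_tU.\label{bounds}
\end{gather}
\end{lemma}

\begin{proof}
For each $\gamma$, the expectation in \eqref{Phi} is affine and non-decreasing in $U$, is non-increasing in $x$, and satisfies the analogue of \eqref{lip}. This gives monotonicity, concavity and \eqref{lip}. Translation invariance is clear, and right-continuity follows from \eqref{lip}. The pay-off is at least $\min\{1,e^{rt}U(x-S_t)\}$, and the choices $\gamma=0$ and $\gamma=t$ give the upper bound in \eqref{bounds}. The semigroup property follows from Lemma~\ref{Lscheme} by concatenating partitions.
\end{proof}

In particular, $\Phi_tU=e^{rt}P_tU$ if $U\le e^{-rt}$, and
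\begin{equation}\label{ends}
\Phi_tU(\pm\infty)=\min\{1,e^{rt}U(\pm\infty)\}.
\end{equation}

Cram\'er's theorem, which on the real line needs no moment assumption \cite{CP}, states that for every $y\in\R$,
\[\lim_{n\to\infty}\frac1n\log\bigl(e^{rn}\P(S_n\ge ny)\bigr)=\Gamma(y):=\inf_{\lambda\ge0}\bigl(\psi(\lambda)-\lambda y\bigr).\]
Since $\psi(0+)=r$ and $\psi(\lambda)\ge\lambda v$, and since $\psi$ is convex, we have
\begin{equation}\label{Gamma}
\Gamma(y)>0\ \text{ for }y<v,\qquad \Gamma(\psi'(\lambda))=H(\lambda)\ \text{ for }0<\lambda<\theta.
\end{equation}

\begin{lemma}\label{Lgrowth}
Let $0<g<\Gamma(y)$. There is a constant $C$ such that, for all profiles $U$, $a\in\R$ and $t\in\T$,
\[U(a)\ge e^{C-gt}\implies\Phi_tU(a+yt-C)\ge7/8.\]
\end{lemma}

\begin{proof}
After a translation and a change of drift, we may take $a=y=0$. Choose an integer $s$ with
\begin{equation}\label{s}
e^{rs}\P(S_s\ge0)\ge2e^{gs},
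\end{equation}
and let $F=\one_{(-\infty,0)}$. For $0\le b\le e^{-rs}$ we have $\Phi_s(bF)=be^{rs}P_sF\ge be^{gs}F$. By induction,
\[\Phi_{js}U\ge\min\{e^{-rs},e^{gsj}U(0)\}F.\]
If $C\ge2gs$, the hypothesis allows us to write $t=js+u$ with $s\le u<2s$ and $e^{gsj}U(0)\ge1$. Then \eqref{bounds} gives $\Phi_tU(-C)\ge P_uF(-C)=\P(S_u>-C)$. This is at least $7/8$ for all $u\le2s$ if $C$ is large.
\end{proof}

We end this section with a normalisation. Fix $\lambda\in(0,\theta]$. The change of coordinates $x\mapsto\lambda(x-c_\lambda t)$ gives a system of the same type, in which $\lambda$ has become $1$ and $c_\lambda$ has become $0$, while the number $H(\lambda)$ is unchanged. We say that this system is {\em normalised at $\lambda$}. It satisfies
\begin{equation}\label{norm}
\psi(1)=0,\qquad \psi'(1-)\le0,\qquad \psi>0>\psi'\ \text{ on }(0,1).
\end{equation}
For a normalised system, let $\Q$ be the law on path space with density $e^{rt+S_t}$ with respect to $\P$ up to each time $t$. Under $\Q$ the process $S$ has stationary independent increments, and $S_1$ is non-lattice and integrable, with
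\begin{equation}\label{Qtail}
\EQ S_1=\psi'(1-)\le0,\qquad \Q(S_1<-y)\le e^{r-y}.
\end{equation}
The stopping problem takes the form
\begin{equation}\label{PhiQ}
\Phi_tU(x)=\inf_\gamma\EQ\left[e^{-S_\gamma}\bigl(\one_{\{\gamma<t\}}+U(x-S_t)\one_{\{\gamma=t\}}\bigr)\right].
\end{equation}
We write $Qh(x):=\EQ h(x-S_1)$. If $h(x)=e^xU(x)$, then $Qh(x)=e^{x+r}P_1U(x)$.

\section{Uniqueness of travelling waves}\label{S:unique}

In this section the system is normalised at some $\lambda\in(0,\theta]$. Call a profile $W$ {\em stationary} if $\Phi_1W=W$, $W(-\infty)=1$ and $W(\infty)=0$. Following the plan used by Carr and Chmaj \cite{CC} for non-local monostable equations, we first find the tail of $W$ and then apply a comparison argument. Renewal theory takes the place of their Tauberian theorem; compare the use of Wiener--Hopf equations in \cite{DR}.

Let $\tau:=\min\{n\in\mathbb N:S_n<0\}$, which is $\Q$-a.s.\ finite by \eqref{Qtail}, and put
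\[\chi:=-S_\tau,\qquad R(z):=\EQ\sum_{0\le n<\tau}\one_{\{S_n\le z\}}.\]
By the duality lemma \cite[XII.2]{Fe}, $R$ is the renewal function of the weak ascending ladder heights. Thus it is finite and subadditive on $[0,\infty)$, with $R(0)\ge1$. Whether $R$ is bounded or not, it follows that
\begin{equation}\label{R}
\frac{R(z+y)}{R(z)}\le C(1+y^+)\ \text{ for }z\ge0,\qquad \lim_{z\to\infty}\frac{R(z+y)}{R(z)}=1.
\end{equation}
Moreover, by \eqref{Qtail}, for $y\ge0$,
\begin{equation}\label{chi}
\Q(\chi>y)=\int\Q(S_1<-y-z)\,R(dz)\le Ce^{-y}.
\end{equation}

\begin{lemma}\label{Ltail}
If $W$ is stationary, then $e^xW(x)/R(x)$ has a limit $\kappa(W)\in(0,\infty)$ as $x\to\infty$.
\end{lemma}

\begin{proof}
Let $h(x):=e^xW(x)$ and $f:=Qh-h$, so that $f(x)=e^x(e^rP_1W-\Phi_1W)(x)$. Choose $x_0$ with $W(x_0)\le e^{-r}$. Stopping before time 1 reduces the pay-off in \eqref{Phi} by at most $e^r$, and it can do so only if $x-S_1<x_0$. Hence
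\[0\le f(x)\le e^{x+r}\P(S_1>x-x_0).\]
Since $\E e^{S_1}<\infty$, the function $(1+x^-)f(x)$ is integrable.

The process $h(x-S_n)-\sum_{j<n}f(x-S_j)$ is a $\Q$-martingale, and $h(x-S_n)\le e^x$ for $n<\tau$. Optional stopping, with monotone and bounded convergence, gives
\[\EQ h(x+\chi)-h(x)=\int f(x-z)\,R(dz).\]
Integrating over $x\in(-\infty,z]$, we obtain
\begin{equation}\label{flux}
\int_0^\infty h(z+y)\Q(\chi>y)\,dy=\int f(y)R(z-y)\,dy.
\end{equation}
As $h$ does not vanish a.e., this shows that $\int f>0$. By \eqref{R}, the right-hand side is at most $CR(z)$ for $z\ge0$, and it is asymptotic to $R(z)\int f$. Since $W$ is non-increasing, $h(z+y)\ge e^{-1}h(z+1)$ for $0\le y\le1$. Thus \eqref{flux} implies that $h(x)\le CR(x^+)$ for all $x$.

Let $z_j\to\infty$ and $h_j:=h(z_j+\cdot)/R(z_j)$. Then $h_j(y)\le C(1+y^+)$ and $\limsup_jh_j(y)\le C$, and $e^{-y}h_j(y)$ is non-increasing. By Helly's theorem, a subsequence converges a.e.\ to a bounded function $h_\infty$. Since $f$ is integrable, $Qh_j-h_j\to0$ in $L^1_{\rm loc}$, and so $Qh_\infty=h_\infty$ a.e. By the Choquet--Deny theorem \cite[XI.9]{Fe}, the bounded continuous solutions of this equation are constant when the step law is non-lattice. Applying this to mollifications, we see that $h_\infty$ is a.e.\ constant. By \eqref{chi} and \eqref{flux}, the constant is $\int f/\EQ\chi$, whatever the subsequence. By monotonicity, $h_j(0)$ converges to the same number.
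\end{proof}

\begin{proposition}\label{Punique}
Any two stationary profiles are translates of each other. A stationary profile $W$ is continuous, and strictly decreasing on $\{W<1\}$.
\end{proposition}

\begin{proof}
Let $W$ be stationary. We claim that, for any profile $V$,
\begin{equation}\label{comp}
V\le\Phi_1V\ \text{ and }\ \limsup_{x\to\infty}V(x)/W(x)\le1\implies V\le W.
\end{equation}
Let $0<b<1$. By concavity, $bV\le\Phi_1(bV)$. Hence, by \eqref{lip}, the function $\varphi(x):=e^x(bV-W)^+(x)$ satisfies $\varphi\le Q\varphi$. It is bounded and tends to $0$ at $\pm\infty$. Since $\Q(|S_n|\le z)\to0$ for each $z$, we get $\varphi\le Q^n\varphi\to0$. Letting $b\to1$ proves \eqref{comp}.

For $z>0$, let $W^z:=W(\cdot-\log z)$. By \eqref{R}, $\kappa(W^z)=z\kappa(W)$. Thus any stationary $V$ has $\kappa(V)=\kappa(W^z)$ for some $z$, and then $V=W^z$ by \eqref{comp}.

Next, let $V=pW^{z_1}+(1-p)W^{z_2}$ with $0<p<1$. Then $V\le\Phi_1V$ by concavity, so \eqref{comp} gives $V\le W^{pz_1+(1-p)z_2}$. Evaluating at $0$, we find that $z\mapsto W(-\log z)$ is concave on $(0,\infty)$. It is also non-decreasing with limit 1. It is therefore continuous, and strictly increasing until it reaches 1.
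\end{proof}

\section{Changing the horizon}\label{S:horizon}

The next result is the main step of the article.

\begin{proposition}\label{Pkey}
Let the system be normalised at some $\lambda\in(0,\theta]$. For each $\ep>0$ there are $\eta>0$ and $t_0$ with the following property. If $t\ge t_0$, $|t'-t|=1$, and the profile $U$ satisfies $U(x)\le e^{\eta t-x}$ for all $x$, then
\[\Phi_tU(x+\ep)\le\Phi_{t'}U(x)+\ep\qquad\text{for all }x\ge-\eta t.\]
\end{proposition}

\begin{proof}
Choose $\delta\in(0,\ep)$ with $e^{2\delta}-1+\delta<\ep$. Constants below do not depend on $t$, $U$, $x$ or $\eta$.

\smallskip\noindent
\emph{Step 1: A stopping time for the horizon $t'$.}
Let $\gamma$ be the optimal rule of Lemma~\ref{Lscheme} for the point $x$ and a partition of $[0,t']$, and let $Z$ be its pay-off in \eqref{PhiQ}. If the partition is fine enough, then
\begin{equation}\label{EZ}
\EQ Z\le\min\{1,\Phi_{t'}U(x)+\delta\}.
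\end{equation}
Since $\psi(1)=0$, all the functions in \eqref{scheme} satisfy $V_j(z)\le e^{\eta t-z}$. On $\{\gamma=s_j\}$ we have $Z=e^{-S_\gamma}V_j(x-S_\gamma)$, and therefore
\begin{equation}\label{Zbound}
Z\le e^{\eta t-x}\le e^{2\eta t}.
\end{equation}
For the same reason, $e^{-S_t}U(x+\delta-S_t)\le e^{2\eta t}$.

\smallskip\noindent
\emph{Step 2: Replacing a piece of the path.}
There are an integer $k\ge2$ and a number $y$ such that
\[\Q(|S_j-y|\le\delta/2)>0\qquad\text{for }j=k-1,k,k+1.\]
Indeed, the local limit theorem \cite{St} says that a non-lattice random walk with mean $m$ and finite variance lies in $jm+[a,b]$ at time $j$ with a probability of exact order $j^{-1/2}$, for any fixed $a<b$. Apply it to the equivalent step law proportional to $e^{-z^2}\Q(S_1\in dz)$, and take $k$ large and $y=km$.

Put $k':=k+t'-t$. Let $A$ be the set of paths $\omega$ of duration $k$ with $|\omega(k)-y|\le\delta/2$. Let $A'$ be the set of paths of duration $k'$ with $|\omega(k')-y|\le\delta/2$ and $\sup|\omega|\le C_0$. For $C_0$ large, both $q:=\Q(A)$ and $q':=\Q(A')$ are positive.

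Let $S$ have law $\Q$. Its $i$th \emph{block} is the path $(S_{(i-1)k+s}-S_{(i-1)k})_{s\le k}$. Let $\sigma_j$ be the index of the $j$th block that belongs to $A$, with $\sigma_0=0$. Let $n$ be the largest integer with $nk<t-1$, and let $M:=\lfloor qn/2\rfloor$. Independently of $S$ and of each other, choose $J$ uniformly in $\{1,\dots,M\}$ and $\omega'$ with law $\Q(\cdot\mid A')$. Put $I:=\sigma_J$, and let $\tilde S$ be the path obtained from $S$ by replacing block number $I$ with $\omega'$, keeping all the other increments.

We have $I=i$ if and only if block $i$ belongs to $A$ and exactly $J-1$ of the earlier blocks do. Given the first $i-1$ blocks, this has probability $(q/M)\one_{\{i\le\sigma_M\}}$. Let $A'_i$ be the event that $(S_{(i-1)k+s}-S_{(i-1)k})_{s\le k'}$ belongs to $A'$. By independence of the increments, for any non-negative measurable $F$,
\begin{equation}\label{law}
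\EQ F(I,\tilde S)=\frac{q}{Mq'}\,\EQ\sum_{i\le\sigma_M}\one_{A_i'}F(i,S).
\end{equation}
In particular, the law of $\tilde S$ has the density
\[D:=\frac{q}{Mq'}\sum_{i\le\sigma_M}\one_{A_i'}\]
with respect to $\Q$. Put $M':=e^{\delta/2}M/q$. If $D>e^\delta$, then either $\sigma_M>M'$ or $\sum_{i\le M'}\one_{A_i'}>e^{\delta/2}q'M'$. Since $k'\le2k$, the events $A_i'$ with $i$ of a given parity are independent. By Hoeffding's inequality, both possibilities have exponentially small probability, and so has the event $\{\sigma_M>n\}$. Moreover, $D\le q\sigma_M/(Mq')$ is bounded in $L^2(\Q)$. Hence there is $\alpha>0$ such that
\begin{equation}\label{small}
\EQ(D-e^\delta)^++\Q(\sigma_M>n)\le Ce^{-\alpha t}.
\end{equation}

\smallskip\noindent
\emph{Step 3: A stopping time for the horizon $t$.}
Let $\tilde\gamma$ and $\tilde Z$ be $\gamma$ and $Z$ evaluated on the path $\tilde S$. Put $a:=k\sigma_{J-1}$ and $b:=k(I-1)$. After time $a$, an observer of $S$ must wait until the end of each block to see whether it is the one to be replaced. Accordingly, define
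\[\gamma^*:=\begin{cases}
\tilde\gamma&\text{if }\tilde\gamma\le a\quad\text{(case 1)},\\
k\lceil\tilde\gamma/k\rceil&\text{if }a<\tilde\gamma\le b\quad\text{(case 2)},\\
b+k&\text{if }b<\tilde\gamma\le b+k'\quad\text{(case 3)},\\
\tilde\gamma+k-k'&\text{if }\tilde\gamma>b+k'\quad\text{(case 4)}.
\end{cases}\]
For fixed $J$ and $\omega'$, this is a stopping time of $S$. To see this, let $\phi(s)$ equal $s$ for $s\le a$, $k\lfloor s/k\rfloor$ for $a\le s<b+k$, and $s+k'-k$ for $s\ge b+k$. Since $a$ and $b+k$ are stopping times, the path of $S$ up to time $s$ determines $\phi(s)$ and the path of $\tilde S$ up to time $\phi(s)$. Furthermore, $\{\gamma^*\le s\}=\{\tilde\gamma\le\phi(s)\}$.

The event $E:=\{I>n,\ \gamma^*>nk\}$ is known at time $nk$. Let $\gamma':=t$ on $E$, and $\gamma':=\gamma^*$ otherwise. Outside $E$, in cases 1--3 we have $\gamma^*\le nk<t$ and $\tilde\gamma<t'$. In case 4 we have $\gamma^*\le t$, with equality if and only if $\tilde\gamma=t'$. Thus $\gamma'$ is a stopping time with values in $\T\cap[0,t]$. Let $Z'$ be its pay-off in \eqref{PhiQ} for the horizon $t$ and the point $x+\delta$. Conditioning on $J$ and $\omega'$, we see that $\Phi_tU(x+\delta)\le\EQ Z'$.

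\smallskip\noindent
\emph{Step 4: Comparison of the pay-offs.}
On $E$ we have $Z'\le e^{2\eta t}$ and $\sigma_M>n$. By \eqref{small}, this event contributes at most $Ce^{(2\eta-\alpha)t}$ to $\EQ Z'$. Now consider the complement of $E$.

In case 1, $Z'=\tilde Z$. In case 4, $|S_{\gamma^*}-\tilde S_{\tilde\gamma}|\le\delta$, and since $U$ is non-increasing, $Z'\le e^\delta\tilde Z$. By \eqref{Zbound} and \eqref{small}, these two cases together contribute at most
\[e^\delta\,\EQ[ZD]\le e^{2\delta}\,\EQ Z+Ce^{(2\eta-\alpha)t}.\]

In case 3, $Z'\le e^{C_0+|y|+\delta}\tilde Z$. At most two indices $i$ satisfy $(i-1)k<\gamma\le(i-1)k+k'$, so by \eqref{law} and \eqref{EZ} the contribution is at most $C/M$.

In case 2, put $l:=\lceil\tilde\gamma/k\rceil$. Then $Z'=e^{-\tilde S_{lk}}$ and $l<I$, and no block of $\tilde S$ with index strictly between $l$ and $I$ belongs to $A$. To apply \eqref{law}, let $\bar\gamma:=k\lceil\gamma/k\rceil$, and let $Y$ be the number of blocks of $S$ after time $\bar\gamma$, up to and including the first one in $A$. At most $Y$ indices $i$ contribute to the sum. The variable $Y$ has mean $1/q$ and is independent of the path up to time $\bar\gamma$. Hence case 2 contributes at most
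\[\frac1{Mq'}\EQ\bigl[e^{-S_{\bar\gamma}}\one_{\{\gamma<t'\}}\bigr]=\frac1{Mq'}\E\bigl[e^{r\bar\gamma}\one_{\{\gamma<t'\}}\bigr]\le\frac{e^{rk}}{Mq'}\EQ Z\le\frac CM.\]

Adding up and using \eqref{EZ}, we obtain
\[\Phi_tU(x+\delta)\le\Phi_{t'}U(x)+e^{2\delta}-1+\delta+C/t+Ce^{(2\eta-\alpha)t}.\]
It remains to take $\eta=\alpha/3$ and $t_0$ large.
\end{proof}

\begin{corollary}\label{Cconv}
Let the system be normalised at some $\lambda\in(0,\theta]$. Suppose that $t_n\to\infty$, $\eta_n\to0$, and that the profiles $U_n$ satisfy
\begin{equation}\label{hyp}
U_n(x)\le e^{\eta_nt_n-x}\ \text{ for all }x,\qquad \Phi_{t_n}U_n(-\eta_nt_n)>1/2.
\end{equation}
Then there is a stationary profile $W$, and suitable translates of $\Phi_{t_n}U_n$ converge to $W$ uniformly.
\end{corollary}

\begin{proof}
Let $m_n:=\inf\{x:\Phi_{t_n}U_n(x)\le1/2\}$. By \eqref{bounds} and \eqref{hyp}, we have $-\eta_nt_n\le m_n<\infty$. Put $V_n:=\Phi_{t_n}U_n(m_n+\cdot)$. By Helly's theorem, every subsequence has a further subsequence along which $V_n$ converges a.e.\ to a profile $W$. By \eqref{lip}, $\Phi_1V_n\to\Phi_1W$ in $L^1_{\rm loc}$ along that subsequence.

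Fix $\ep>0$ and $z\in\R$. For large $n$, Proposition~\ref{Pkey} applies at $x=m_n+z$ to the horizons $t_n$ and $t_n+1$, in either order. In the limit,
\[W(z+\ep)\le\Phi_1W(z)+\ep,\qquad\Phi_1W(z+\ep)\le W(z)+\ep\]
for a.e.\ $z$. Hence $\Phi_1W=W$. Furthermore, $W(0-)\ge1/2\ge W(0)$, so \eqref{ends} gives $W(-\infty)=1$ and $W(\infty)=0$. By Proposition~\ref{Punique}, $W$ is continuous and is the only stationary profile with $W(0)=1/2$. Thus the whole sequence converges, and the convergence is uniform by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Twaves}]
Let $W$ be a wave with speed $c$, and let $y<v$. By \eqref{Gamma} and Lemma~\ref{Lgrowth}, $W((y-c)t-C)\ge7/8$ for some $C$ and all large $t$. Hence $c\ge y$, and so $c\ge v$.

Now normalise the system at $\lambda$, and let $U(x)=\min\{1,e^{-x}\}$. For $\mu\in(0,1)$ put $y=\psi'(\mu)<0$ and $g=\mu|y|$. Then $\Gamma(y)=\psi(\mu)+g>g$ by \eqref{norm}. Lemma~\ref{Lgrowth} with $a=gt-C$ gives
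\[\Phi_tU\bigl(-(1-\mu)|y|t-2C\bigr)\ge7/8\]
for large $t$. Since $(1-\mu)|y|\to0$ as $\mu\to1$, condition \eqref{hyp} holds with $U_n=U$ and suitable $t_n$ and $\eta_n$. Thus a stationary profile $W$ exists.

For $s\in\T$, the profile $\Phi_sW$ is also stationary, so it equals $W(\cdot-a(s))$ for some $a(s)$. The function $a$ is additive with $a(1)=0$. In continuous time, \eqref{bounds} shows that $a(s)\to0$ as $s\to0$. Hence $a=0$, and $W$ is a travelling wave. The remaining statements are contained in Proposition~\ref{Punique}.
\end{proof}

The next result identifies our waves with those of \cite{GJ}. It is the identity of \cite{EJ} for a linear boundary.

\begin{proposition}\label{qsd}
Let $X>0$ be independent of $S$, with a continuous tail function $W(x)=\P(X>x)$. Suppose that its law is quasi-stationary in the sense that
\[\P\Bigl(X+S_t-ct>x,\ \inf_{s\le t}(X+S_s-cs)>0\Bigr)=e^{-rt}W(x)\]
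for all $x$ and $t$. Then $W$ is a travelling wave with speed $c$.
\end{proposition}

\begin{proof}
We may take $c=0$. The hypothesis implies $W\le T_sW$ for all $s$, so $W\le\Phi_tW$ by Lemma~\ref{Lscheme}. The reverse inequality is trivial for $x\le0$. For $x\ge0$, let $Y_t:=\max\{x,\sup_{s\le t}S_s\}-S_t$, which is the Markov process $x-S$ reflected at zero. By time reversal, the hypothesis says that $e^{rt}\E W(Y_t)=W(x)$. Thus $e^{rt}W(Y_t)$ is a martingale. Stop it at $\gamma=t\wedge\inf\{s:S_s\ge x\}$. Since $W=1$ on $(-\infty,0]$, its value there is the pay-off of $\gamma$ in \eqref{Phi}. Hence $\Phi_tW(x)\le W(x)$.
\end{proof}

\section{The particle system}\label{S:particles}

For a free system, let $G_t(x)$ be the number of particles in $(x,\infty)$ at time $t$, divided by $N$. The many-to-one formula reads $\E G_t=e^{rt}P_tG_0$. The size of a free system is non-decreasing and tends to infinity a.s. Its families are independent, and their sizes have finite second moments. We use the following standard couplings, see \cite{BG,DR,DFPS}.

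\begin{lemma}\label{Lcouple}
{\rm(i)} The free system with the same initial configuration can be coupled with the $N$-particle system so that $U^N_t\le G_t$.

{\rm(ii)} The free system started from some of the $N$ particles can be coupled with the $N$-particle system so that $G_t\le U_t^N$ whenever its size at time $t$ is at most $N$.
\end{lemma}

\begin{proof}
For (i), obtain the $N$-particle system by pruning the free one. For (ii), pair the $j$th rightmost particles of the two systems, and give paired particles the same increments and births. This preserves the order of the tail functions until a removal. A removal replaces the larger tail function by its minimum with 1, which preserves the order if $G\le1$. Renew the pairing after each removal. Once the free system has more than $N$ particles, let it evolve independently.
\end{proof}

The proof of the next estimate follows the method of upper and lower approximations in \cite{DFPS,BBP,BBNP}.

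\begin{proposition}\label{hydro}
There is a constant $C$ such that, for all $N$, all initial configurations and all integers $\ell\ge0$,
\[\E\|U^N_\ell-\Phi_\ell U^N_0\|\le Ce^{r\ell}N^{-1/6}.\]
\end{proposition}

\begin{proof}
By the Markov property and \eqref{lip}, it suffices to consider $\ell=1$. We first show that a free system started from at most $N$ particles satisfies
\begin{equation}\label{GC}
\E\|G_s-e^{rs}P_sG_0\|\le CN^{-1/3},\qquad s\le1.
\end{equation}
Choose $-\infty=x_0<\dots<x_m=\infty$, with $m\le CN^{1/3}$, so that $\E G_s$ varies by at most $N^{-1/3}$ on each $(x_j,x_{j+1})$. By monotonicity, the norm in \eqref{GC} is at most $N^{-1/3}$ plus the largest deviation of one of the variables $G_s(x_j)$, $G_s(x_j-)$ from its mean. Each of them has variance at most $C/N$, so this largest deviation has expectation at most $C(m/N)^{1/2}$. This proves \eqref{GC}.

In discrete time $U^N_1=\min\{1,G_1\}$, and the result follows. In continuous time, let $n=\lceil N^{1/6}\rceil$, $\delta=1/n$, $b=e^{-2r\delta}$ and $V_j=T_\delta^jU_0^N$. Define
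\[e_j^+:=\E\|(U^N_{j\delta}-V_j)^+\|,\qquad e_j^-:=\E\|(bV_j-U^N_{j\delta})^+\|.\]
We claim that
\begin{equation}\label{rec}
e^\pm_{j+1}\le e^{r\delta}e_j^\pm+CN^{-1/3}.
\end{equation}
For $e^+$, this follows from Lemma~\ref{Lcouple}(i), \eqref{GC} and $U^N\le1$. For $e^-$, start a free system at time $j\delta$ from the $\lfloor bN\rfloor$ rightmost particles. Their profile is at least $\min\{b,U^N_{j\delta}\}-1/N$. By Chebyshev's inequality, the size exceeds $N$ after time $\delta$ with probability at most $C/(N\delta^2)\le CN^{-1/3}$. Since $bV_j\le b$ and $e^{r\delta}P_\delta(bV_j)\ge bV_{j+1}$, Lemma~\ref{Lcouple}(ii) and \eqref{GC} give \eqref{rec}.

Thus $e_n^\pm\le CN^{-1/6}$. Finally, $1-b$ and $\|V_n-\Phi_1U_0^N\|$ are $O(\delta)$, the latter by Lemma~\ref{Lscheme}.
\end{proof}

Proposition~\ref{hydro} does not detect the descendants of a single particle. For these we need a version of Lemma~\ref{Lgrowth}.

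\begin{lemma}\label{LgrowthN}
Let $0<g<\Gamma(y)$ and $0<\ep<1$. There is a constant $C$ such that, for $N\ge C$, $t\le\sqrt N$, $a\in\R$ and any initial configuration,
\[U_0^N(a)\ge e^{C-gt}\implies\P\bigl(U^N_t(a+yt-C)\ge3/4\bigr)\ge1-\ep.\]
\end{lemma}

\begin{proof}
Again take $a=y=0$ and $s$ as in \eqref{s}. Let $\bar n:=\lfloor e^{-rs}N/2\rfloor$. Suppose that a half-line $(z,\infty)$ contains at least $n$ particles, where $1\le n\le\bar n$. Run a free system from $n$ of them for time $s$. Its size has mean $e^{rs}n\le N/2$, the number of its particles in $(z,\infty)$ has mean at least $2e^{gs}n$, and both have variance $O(n)$. By Chebyshev's inequality and Lemma~\ref{Lcouple}(ii),
\begin{equation}\label{step}
\P\bigl(NU^N_s(z)\ge e^{gs}n\bigr)\ge1-C_1/n.
\end{equation}

Choose an integer $n_0$ with $C_1\sum_{j\ge0}e^{-gsj}/n_0\le\ep/4$. Then choose an integer $s_0$ and $z<0$ such that, for each $u\in\T\cap[s_0,s_0+s]$, the free family of a particle at the origin has at least $2n_0$ members in $(z,\infty)$ at time $u$ with probability at least $1-\ep/8$. Let $b_1:=e^{-r(s_0+s)}\ep/4$ and $b_2:=\min\{b_1/2,e^{-rs}/4\}$. By Lemma~\ref{Lgrowth}, there are an integer $s_1$ and a constant $C_2$ such that
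\begin{equation}\label{last}
U(z)\ge b_2\implies\Phi_{s_1}U(-C_2)\ge7/8.
\end{equation}
If $C\ge g(s_0+s+s_1)$, the hypothesis allows us to write $t=u+js+s_1$ with $u\in[s_0,s_0+s]$, $j\ge0$ and $e^{gsj}U^N_0(0)\ge1$.

Start a free system from $n:=\min\{NU^N_0(0),\lfloor b_1N\rfloor\}\ge1$ of the particles in $(0,\infty)$. By Markov's inequality, its size at time $u$ exceeds $N$ with probability at most $\ep/4$. Likewise, more than half of its families have fewer than $2n_0$ members in $(z,\infty)$ with probability at most $\ep/4$. Thus $NU^N_u(z)\ge n_0n$ with probability at least $1-\ep/2$. Applying \eqref{step} $j$ times, we obtain
\[NU^N_{u+js}(z)\ge\min\{\bar n,e^{gsj}n_0n\}\ge b_2N,\]
except with an additional probability of at most $\ep/4+C_1j/\bar n$. Since $j\le\sqrt N$, the result follows from \eqref{last} and Proposition~\ref{hydro} when $C$ is large.
\end{proof}

We can now show that the shape of the population is determined once its position is known up to a small multiple of $\log N$.

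\begin{proposition}\label{Pcrit}
Let the system be normalised at $\lambda\in(0,\theta]$, and let $\ep>0$. There is $\zeta>0$ such that, for all large $N$, all $t\ge r^{-1}\log N$ and all initial configurations with $N^{-1}\sum_ie^{X_i(0)}\le N^\zeta$,
\[\E\,d_\lambda(U^N_t)\le\ep+\P\bigl(U^N_t(-\zeta\log N)<3/4\bigr).\]
Here $d_\lambda$ is the distance to the wave that is at rest in the new coordinates.
\end{proposition}

\begin{proof}
By Corollary~\ref{Cconv}, there is $\eta>0$ such that, for all large $\ell$, the conditions
\begin{equation}\label{hyp2}
U(x)\le e^{\eta\ell-x}\ \text{ for all }x,\qquad\Phi_\ell U(-\eta\ell)>1/2
\end{equation}
imply $d_\lambda(\Phi_\ell U)\le\ep/2$. Take $\ell=\lfloor\log N/(7r)\rfloor$ and $\zeta=\eta/(15r)$, so that $2\zeta\log N\le\eta\ell$ for large $N$. Let $U:=U^N_{t-\ell}$.

Since $\psi(1)=0$, Lemma~\ref{Lcouple}(i) gives $\E[N^{-1}\sum_ie^{X_i(t-\ell)}]\le N^\zeta$. Hence, with probability at least $1-N^{-\zeta}$, we have $U(x)\le N^{2\zeta}e^{-x}$ for all $x$. By Proposition~\ref{hydro},
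\[\E\|U^N_t-\Phi_\ell U\|\le CN^{1/7-1/6}\to0.\]
Consequently, \eqref{hyp2} holds on the event $\{U^N_t(-\zeta\log N)\ge3/4\}$, apart from a set of probability $o(1)$. The result follows, since $d_\lambda$ is bounded by 1 and is 1-Lipschitz for the supremum norm.
\end{proof}

\section{The time of selection}\label{S:time}

\begin{proof}[Proof of Theorem~\ref{Tfast}]
Normalise the system at $\lambda$. After a translation, one particle starts at $\log N$ and the others start in $(-\infty,0]$, so $N^{-1}\sum_ie^{X_i(0)}\le2$. In the new coordinates, $t_N\sim\log N/H(1)$ and $0<H(1)=-\psi'(1)<r$.

Let $\ep\in(0,1)$, and take $\zeta$ from Proposition~\ref{Pcrit}. Choose $\mu<1$ so close to 1 that $y:=\psi'(\mu)$ satisfies $|y|/H(1)<1+\zeta$. By \eqref{Gamma}, we can choose $g$ with $H(1)<g<H(\mu)=\Gamma(y)$. For large $N$, Lemma~\ref{LgrowthN} applies with $a=\log N-1$, since $U_0^N(a)=1/N\ge e^{C-gt_N}$. Moreover,
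\[a+yt_N-C=\bigl(1-|y|/H(1)+o(1)\bigr)\log N\ge-\zeta\log N.\]
Proposition~\ref{Pcrit} now gives $\E\,d_\lambda(U^N_{t_N})\le2\ep$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
By the Markov property, $\Delta_N(t)$ is non-increasing in $t$.

Suppose first that $\liminf t_N/\log N<K_*$. Choose $\lambda<\theta$ such that $t_N\le t_N':=\lfloor\log N/H(\lambda)\rfloor$ for infinitely many $N$. For these $N$, Theorem~\ref{Tfast} gives
\[\Delta_N(t_N)\ge\Delta_N(t_N')\ge d_\theta(W_\lambda)-o(1).\]
The continuous profiles $W_\lambda$ and $W_\theta$ have different speeds, so they are not translates of each other, and $d_\theta(W_\lambda)>0$.

For the converse, it suffices to find, for each $\ep\in(0,1)$, a number $K<K_*$ such that $\Delta_N(\lfloor K\log N\rfloor)\le3\ep$ for large $N$. Normalise the system at $\theta$, so that $v=0$, and take $\zeta$ from Proposition~\ref{Pcrit}. Choose $\mu\in(0,1)$ with $1/\mu<1+\zeta/3$, and let $y:=\psi'(\mu)<0$. Since $\Gamma(y)=H(\mu)=\psi(\mu)+\mu|y|$, we can choose $g$ and then $K$ with
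\[\max\{\mu|y|,H(1)\}<g<\Gamma(y),\qquad 1/g<K<K_*.\]
Note that $K>1/r$. Put $t:=\lfloor K\log N\rfloor$.

Consider an arbitrary initial configuration, and translate it so that $\sup_xe^xU^N_0(x)=1$. The position $X$ of the $j$th particle from the right then satisfies $e^X\le N/j$, so
\[N^{-1}\sum_ie^{X_i(0)}\le1+\log N\le N^\zeta\]
for large $N$. Choose $a$ with $U^N_0(a)\ge e^{-a-1}$. Since $1/N\le U_0^N(a)\le\min\{1,e^{-a}\}$, we have $-1\le a\le\log N$.

Apply Lemma~\ref{LgrowthN} with the time $t_1:=\lceil(a+1+C)/g\rceil$. With probability at least $1-\ep$ we have $U^N_{t_1}(a_1)\ge3/4$, where
\[a_1:=a+yt_1-C=a(1-|y|/g)+O(1)\ge-\tfrac13\zeta\log N-O(1).\]
Since $K>1/g$, the remaining time $t-t_1$ tends to infinity, uniformly in the configuration. Let $y':=-\zeta/(3K)$. Then $\Gamma(y')>0$ by \eqref{Gamma}, so Lemma~\ref{LgrowthN} can be applied again from time $t_1$, with the slope $y'$. With probability at least $1-2\ep$ we obtain $U^N_t(a_2)\ge3/4$, where
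\[a_2=a_1+y'(t-t_1)-O(1)\ge-\tfrac23\zeta\log N-O(1).\]
None of the constants depends on the configuration. Thus Proposition~\ref{Pcrit} gives $\Delta_N(t)\le3\ep$ for large $N$.
\end{proof}

\begin{remark}
An exponential moment is necessary. Suppose that $\psi=\infty$ on $(0,\infty)$, so that $\Gamma\equiv r$. The proofs of Lemma~\ref{Lgrowth} and Proposition~\ref{hydro} do not use (A2). Suppose that $\Delta_N(t_N)\to0$ for some $t_N$, with $W_\theta$ replaced by some profile $W$ with limits 1 and 0. Then also $\Delta_N(t_N+1)\to0$, and Proposition~\ref{hydro} shows that $\Phi_1W$ is a uniform limit of translates of $W$. The shifts are bounded by \eqref{ends}, so $\Phi_1W\le W(\cdot-c)$ for some $c$. Hence $\Phi_nW\le W(\cdot-cn)$ for all $n$, which contradicts Lemma~\ref{Lgrowth} with $y>c$.
\end{remark}

\section{Equilibrium}\label{S:eq}

\begin{proof}[Proof of Theorem~\ref{Teq}]
Under an invariant law, $\E\,d_\theta(U^N)\le\Delta_N(t)$ for every $t$, so the last statement follows from Theorem~\ref{Tmain}. For the first statement we verify Doeblin's condition; similar arguments appear in \cite{DR,BT}.

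Place the rightmost initial particle, the \emph{leader}, at the origin. Attach a free family to each initial particle, and obtain the $N$-particle system by pruning. Ties are broken lexicographically, with the leader first and with siblings listed from right to left. It suffices to find an event of positive probability, defined in terms of these families and not of the initial positions, on which the configuration at some fixed time is a function of the leader's family alone.

In discrete time, $\xi^*:=\max_i\xi_i$ is not a.s.\ constant, since otherwise $e^r\P(S_1=\bar s)\ge1$ and (A2) fails. Hence there are $a<b$ and $C$ such that three kinds of litter, each with all displacements in $[-C,C]$, have positive probability: \emph{slow} ones with $\xi^*\le a$, \emph{fast} ones with $\xi^*\ge b$, and \emph{large} ones with $\nu\ge2$. Choose integers $m$ and $n$ with $2^m\ge N$ and $n(b-a)>2Cm$. Require that during the first $n$ generations the leader, its rightmost child, and so on, have fast litters, while all other particles have slow ones. Require also that all litters in the next $m$ generations are large.

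Consider the broken line from the origin with slope $a$ up to time $n$ and slope $C$ thereafter. Apart from the leader at time 0, a particle on or to the left of this line has all its children on or to the left of it. Thus the survivors strictly to the right of the line are determined by the leader's family. At time $n$ there is a survivor in $[nb,\infty)$, and so at time $n+m$ all $N$ survivors lie in $[nb-Cm,\infty)$. This is strictly to the right of the line.

In continuous time, suppose first that $L$ is not deterministic, and choose $a<b$ with $\P(L_1\le a)\P(L_1\ge b)>0$. Require that there are no births in $[0,n]$, and that in this period the leader's increment is at least $nb$ and those of the others are at most $na$. In $[n,n+1]$, require that the leader gives birth $N-1$ times, that no other particle gives birth, and that all movements and birth displacements are bounded by a large constant $C$. If $n(b-a)>4C$, only the leader and its children remain. If $L$ is deterministic, then (A2) forces $\rho((0,\infty))>0$. In this case require exactly $N-1$ births in $[0,1]$, the first by the leader and each later one by the latest newborn, all with positive displacement.
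\end{proof}

\begin{remark}
Theorem~\ref{Teq} is stated up to translation, because a downward jump of $L$ may leave a single particle behind the bulk. In discrete time, and also when $L=0$, the profile may be centred at the leftmost particle, as in the conjecture of \cite{GJ}. To see this, let $W$ be the translate of $W_\theta$ with $\{W=1\}=(-\infty,0]$, and translate the stationary system so that $\|U_0^N-W\|\to0$ in probability.

In discrete time, the leftmost survivor at time 1 is the point where $G_1$ crosses the level 1. The function $P_1W$ is continuous, and strictly decreasing where it is less than 1. By \eqref{GC}, the crossing point therefore tends to $v$, while $U^N_1\to W(\cdot-v)$.

If $L=0$, then $U^N_t$ is non-decreasing in $t$. There are $o(N)$ particles in $(-\infty,0]$, and while any remain, one is removed at each birth in $(0,\infty)$. Such births occur at a rate of order $N$. Hence $U_s^N(0)=1$ with probability tending to 1, for each fixed $s\in(0,1)$. Also, $W-o(1)\le U^N_s\le e^{rs}P_sW+o(1)$. For small $s$, the profile at time $s$ is thus close to $W$ and the leftmost particle is close to 0. In both cases the claim follows by stationarity.
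\end{remark}

\end{document}
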